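\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\NE}{\mathsf{NE}}
\newcommand{\LINH}{\mathsf{LINH}}
\newcommand{\para}{\mathsf{para}\text{-}}
\newcommand{\paraAC}{\para\mathsf{AC}^0}
\newcommand{\phalt}{p\text{-}\textup{\textsc{Halt}}}
\newcommand{\ptruth}{p\text{-}\Delta_0\text{-}\textup{\textsc{Truth}}}
\newcommand{\num}{\mathit{num}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\dv}{\mathbin{\mathrm{div}}}
\newcommand{\pprob}[4]{\begin{center}\fbox{\begin{tabular}{rp{10.5cm}}
\multicolumn{2}{l}{$#1$}\\ \textit{Instance:}&#2.\\
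\textit{Parameter:}&#3.\\ \textit{Problem:}&#4\end{tabular}}\end{center}}

\title{$\Delta_0$ truth, parameterized halting and\\ the MRDP theorem with short witnesses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, M\"uller and Yokoyama proved that $\NE\not\subseteq\LINH$ if the truth problem for $\Delta_0$-formulas, parameterized by the formula size $k$, is in $\para\NP$. We weaken the hypothesis to nondeterministic time $n^{2^{o(k)}}$, where exhaustive search takes $n^{2^{O(k)}}$. We strengthen the conclusion to their conjecture that the parameterized halting problem is not in $\paraAC$. We then show that such upper bounds are equivalent to the provability of weak forms of the MRDP theorem in true $\Pi_1$-theories. This rests on an unconditional result: every $\NP$ relation has a Diophantine definition with witnesses of polynomial length. It answers the question $\mathsf D=\NP$ posed by Adleman and Manders in 1976.
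\end{abstract}

\section{Introduction}

\subsection{$\Delta_0$ truth and the halting problem}
Chen, M\"uller and Yokoyama \cite{cmy} relate two parameterized problems.
\pprob{\ptruth}{a $\Delta_0$-formula $\varphi(x)$ and a unary number $n$}{$k:=|\varphi|$}{Is $\varphi(n)$ true?}
\pprob{\phalt}{a nondeterministic machine $\mathbb M$ and a unary number $n$}{$|\mathbb M|$}{On the empty input, has $\mathbb M$ an accepting run of length $\le n$?}
They conjecture that $\phalt\notin\paraAC$, and show that this would imply $\NE\not\subseteq\LINH$. No converse is known. Their main theorem \cite[Theorem 4.3]{cmy} derives $\NE\not\subseteq\LINH$ from $\ptruth\in\para\NP$, and has three variants for deterministic time and for space.

We improve the hypothesis as well as the conclusion. Let $\Tr(\varphi):=\{1^n\mid\N\models\varphi(n)\}$.

\begin{theo}\label{thm:upper}
Let $g(k)=2^{o(k)}$. Assume that for every $\Delta_0$-formula $\varphi(x)$ the set $\Tr(\varphi)$ is accepted in nondeterministic time $O(n^{g(|\varphi|)})$. Then $\phalt\notin\paraAC$, and hence $\NE\not\subseteq\LINH$.
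\end{theo}

Membership in $\para\NP$ gives the hypothesis with constant $g$. Here $g$ may be unbounded, and the machines need not be computable from $\varphi$. Exhaustive search achieves $g(k)=2^{O(k)}$, so replacing $o$ by $O$ would amount to proving the conjecture. Theorem~\ref{thm:four} improves the three variants in the same way.

\subsection{The MRDP theorem with short witnesses}
The upper bounds in \cite{cmy} come from provability assumptions about the Matiyasevich--Robinson--Davis--Putnam (MRDP) theorem: a provable Diophantine definition has bounded witnesses, and these can be guessed. To reverse this, one must turn a fast nondeterministic algorithm into an equation with small solutions.

This is a problem of Adleman and Manders \cite{am}. They defined the class $\mathsf D$ of relations given by a fixed polynomial equation whose unknowns are restricted to polynomial length, and asked whether $\mathsf D=\NP$; see also \cite{lag}. It is known that $\mathsf D$ contains the graph of exponentiation \cite{am} and $\NP$-complete problems \cite{ma}, and that one gets all of $\NP$ if bitwise conjunction is allowed in the equations \cite{jm}. The recent single-fold theorem \cite{oai,co} makes the witnesses of Diophantine definitions unique, but does not assert a polynomial bound on their length. To our knowledge the question has remained open. We prove:

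\begin{theo}\label{thm:DNP}
For every $R\subseteq\N^r$ in $\NP$ there is a polynomial $P(\bar x,\bar y)$ with integer coefficients such that for all $\bar a\in\N^r$:
\begin{enumerate}\itemsep=0pt
\item[(i)] if $\bar a\in R$, then $P(\bar a,\bar y)=0$ has a solution in $\N$ of length polynomial in the length of $\bar a$;
\item[(ii)] if $\bar a\notin R$, then $P(\bar a,\bar y)=0$ has no solution in $\N$.
\end{enumerate}
In particular, $\mathsf D=\NP$.
\end{theo}

Item (ii) excludes solutions of every size. This is more than $\mathsf D=\NP$ asks for, and we need it below.

\subsection{Provability}
Let $e\ge1$ be an integer. A theory $T$ \emph{proves MRDP for $\varphi(\bar x)$ at level $e$} if there are terms $p,q$ such that $T$ proves
\begin{equation}\label{eq:level}
\textstyle\bigwedge_i 2^{x_i^e}\le z\ \to\ \big(\varphi(\bar x)\leftrightarrow\exists\bar y\; p(\bar x,\bar y)=q(\bar x,\bar y)\big).
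\end{equation}
Proving \emph{MRDP for small numbers}, in the sense of \cite{cmy}, means level $1$ for all $\Delta_0$-formulas. Proving \emph{MRDP} means that the premise of \eqref{eq:level} can be dropped for all of them.

\begin{theo}\label{thm:main}
The following are equivalent, and each implies $\phalt\notin\paraAC$.
\begin{enumerate}\itemsep=0pt
\item[(i)] For some $g(k)=2^{o(k)}$, every $\Tr(\varphi)$ is accepted in nondeterministic time $O(n^{g(|\varphi|)})$.
\item[(ii)] For some $g(k)=2^{o(k)}$, some true $\Pi_1$-theory proves MRDP for every $\Delta_0$-formula $\varphi(x)$ at level $g(|\varphi|)$.
\end{enumerate}
With $2^{O(k)}$ in place of $2^{o(k)}$, both statements are true.
\end{theo}

We also characterize the original hypotheses of \cite{cmy}. Let $\ptruth^*$ be the version of $\ptruth$ for formulas $\varphi(x_1,\dots,x_r)$, with $r$ unary numbers as input and parameter $|\varphi|+r$. We write c.e.\ for computably enumerable.

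\begin{theo}\label{thm:exact}\
\begin{enumerate}\itemsep=0pt
\item[(i)] $\ptruth\in\para\NP$ if and only if, for some $e$, some true c.e.\ $\Pi_1$-theory proves MRDP at level $e$ for all $\Delta_0$-formulas $\varphi(x)$.
\item[(ii)] $\ptruth^*\in\para\NP$ if and only if some true c.e.\ $\Pi_1$-theory proves MRDP for small numbers.
\item[(iii)] $\NP=\coNP$ if and only if $\Omega_1$ together with the true $\Pi_1$-sentences proves MRDP.
\end{enumerate}
\end{theo}

The directions from right to left are due, in essence, to \cite[Theorem 5.4]{cmy} for (i) and (ii), and to Wilkie \cite{wil} for (iii). The converses are new.

\subsection{Outline}
After the preliminaries, Section~\ref{sec:upper} proves Theorem~\ref{thm:upper} by diagonalization. Sections~\ref{sec:succ} and~\ref{sec:NP} prove Theorem~\ref{thm:DNP} and can be read independently of Section~\ref{sec:upper}. Section~\ref{sec:prov} proves Theorems~\ref{thm:main} and~\ref{thm:exact}, and Section~\ref{sec:comp} compares the hypotheses.

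The proof of Theorem~\ref{thm:DNP} borrows three ideas. Bounding Pell indices by heights on an elliptic curve is taken from \cite{oai}; see also \cite{co}. Encoding independent binary choices by one quadratic congruence is the device of Manders and Adleman \cite{ma}. Checking a computation with $0/1$ digit vectors goes back to \cite{am,jm}. What has been missing is a Diophantine definition of the coefficients of the congruence, which in \cite{ma} are computed by a reduction. We obtain one from the B\'ezout identity of two consecutive Legendre polynomials. It yields the Taylor polynomials of the logarithm, and from these we get summation over ranges of polynomial size.

\section{Preliminaries}

\subsection{Complexity}
We follow the conventions of \cite{cmy}. Turing machines have several tapes and alphabet $\{0,1\}$, and are identified with their codes. For a string $x$, the number $\num(x)$ has binary expansion $1x$. The pair $\langle x,y\rangle$ consists of $x$ and $y$ with all bits doubled, separated by $01$. Logarithms in estimates are binary.

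$\LINH$ is the linear time hierarchy, and $\mathsf E$ and $\NE$ are deterministic and nondeterministic time $2^{O(n)}$. For parameter $k$ and computable $f$, the classes $\mathsf{FPT}$ and $\para\NP$ allow time $f(k)n^{O(1)}$, and $\para\mathsf L$ and $\para\mathsf{NL}$ allow space $f(k)+O(\log n)$. A parameterized problem is \emph{almost tally} if its instances are pairs $\langle1^n,x\rangle$ with $|x|$ computably bounded in the parameter.

Let $\mathcal S(x)$ be the structure on the positions of $x$ with $<$, the graphs of $+$ and $\times$, and a predicate for the ones of $x$. We need two facts about $\paraAC$, the parameterized version of dlogtime uniform $\mathsf{AC}^0$.

\begin{theo}[{\cite[Corollary 2.7]{cmy}}]\label{thm:fo}
Let $(Q,\kappa)\in\paraAC$, where $Q$ is decidable and $\kappa$ is $\mathsf{AC}^0$-computable. There are a computable $h$ and a first-order sentence that, for all $x$ with $|x|\ge h(\kappa(x))$, holds in $\mathcal S(x)$ exactly if $x\in Q$.
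\end{theo}

\begin{theo}[{\cite[Corollary 3.11, Lemma 3.12]{cmy}}]\label{thm:tally}
Let $(\mathsf C,\mathsf C')$ be one of $(\NE,\para\NP)$, $(\mathsf E,\mathsf{FPT})$, $(\mathsf{NLINSPACE},\para\mathsf{NL})$, $(\mathsf{LINSPACE},\para\mathsf L)$. If $\mathsf C\subseteq\LINH$, then $\paraAC$ contains every almost tally problem in $\mathsf C'$.
\end{theo}

\subsection{Formal arithmetic}
The language is $\{+,\times,0,1,<\}$. Formulas may reuse variables, and formulas over a fixed finite set of variables have codes of length linear in their number of symbols. The bit predicate and $2^x\le z$ are $\Delta_0$, and the $\Delta_0$-definable relations are those in $\LINH$ \cite[Chapter V]{hp}. The theory $I\Delta_0$ has a true c.e.\ $\Pi_1$-axiomatization. The axiom $\Omega_1$ states that $x^{\log x}$ is total. We write $\|\bar x\|$ for the total binary length of $\bar x$.

\begin{theo}[Parikh \cite{par}; see {\cite[Chapter V]{hp}}]\label{thm:parikh}
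Let $T\supseteq I\Delta_0$ be a $\Pi_1$-theory and $\varphi$ a $\Delta_0$-formula. If $T$ proves $\exists\bar y\,\varphi(\bar x,\bar y)$, then it proves this with $\bar y$ bounded by a term in $\bar x$. For $T+\Omega_1$ the same holds with a bound $2^{(\|\bar x\|+2)^d}$, where $d\in\N$.
\end{theo}

A term of length $l$ maps arguments $\le B$ to a value $\le B^l$, for $B\ge2$. The lengths of nested bounding terms in a formula of size $k$ have sum $\le k$, and hence product $\le2^k$. So exhaustive search decides $\varphi(n)$ in space $2^{O(k)}\log n$ and time $O(n^{2^{O(k)}})$.

\subsection{Pell equations and heights}
Let $u_b(0)=0$, $u_b(1)=1$ and $u_b(k+2)=bu_b(k+1)-u_b(k)$.

\begin{lem}[{see \cite[Chapter 2]{mat}}]\label{lem:pell}
Let $b\ge4$. The solutions $x>y\ge0$ of $x^2-bxy+y^2=1$ in integers are the pairs $(x,y)=(u_b(k+1),u_b(k))$ for $k\in\N$. For every $a\ge1$ they satisfy
\[
(b-1)^k\le x\le b^k,\qquad y\equiv k\pmod{b-2},\qquad x-(b-a)y\equiv a^k\pmod{ab-a^2-1}.
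\]
\end{lem}

For a reduced fraction put $H(p/q):=\max\{|p|,|q|\}$. The rational points of the elliptic curve $\eta^2+\eta=\xi^3-\xi$ form an infinite cyclic group generated by $P_0=(0,0)$ \cite[curve 37A1]{cre}. Let $\xi_k$ be the first coordinate of $kP_0$. By the N\'eron--Tate theorem \cite[Theorem VIII.9.3]{sil} there is $\theta>0$ such that
\begin{equation}\label{eq:height}
\log H(\xi_k)=\theta k^2+O(1)\qquad(k\ne0).
\end{equation}
If $kP_0=(\xi,\eta)$ and $\xi\neq0$, that is, $|k|\ge2$, then the chord rule gives $\xi_{k+1}=(\eta/\xi)^2-\xi$ and $\xi_{k-1}=((\eta+1)/\xi)^2-\xi$.

\section{Upper bounds on $\ptruth$}\label{sec:upper}

In this section we prove Theorem~\ref{thm:upper} together with its variants. We consider four \emph{models}: nondeterministic time, deterministic time, nondeterministic space and deterministic space. In the time models, the \emph{cost} of a run is its length. In the space models it is $2^s$, where $s$ is the number of work tape cells visited.

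The \emph{halting problem} of a model asks, given $\langle1^N,\mathbb M\rangle$ with parameter $|\mathbb M|$, whether $\mathbb M$ has an accepting run of cost $\le N$ on the empty input. The first of these problems is $\phalt$. All four are almost tally. Direct simulation with a step counter puts them in $\para\NP$, $\mathsf{FPT}$, $\para\mathsf{NL}$ and $\para\mathsf L$, respectively.

\begin{theo}\label{thm:four}
Fix a model and let $g(k)=2^{o(k)}$. Assume that every $\Tr(\varphi)$ is accepted in this model with cost $O(n^{g(|\varphi|)})$. Then the halting problem of the model is not in $\paraAC$. Hence $\LINH$ does not contain $\NE$, $\mathsf E$, $\mathsf{NLINSPACE}$ or $\mathsf{LINSPACE}$, respectively.
\end{theo}

\begin{proof}
The last sentence follows from Theorem~\ref{thm:tally}. We may take $g$ to be nondecreasing. Suppose the halting problem is in $\paraAC$. The length and the bits of $\langle1^N,\mathbb M\rangle$ are $\Delta_0$-definable from $N$ and $\num(\mathbb M)$. So Theorem~\ref{thm:fo} gives a computable $h$ and a $\Delta_0$-formula $\sigma(x,u)$ such that for $N\ge h(|\mathbb M|)$:
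\begin{equation}\label{eq:sigma}
\N\models\sigma(N,\num(\mathbb M))\iff\mathbb M\text{ accepts the empty input with cost }\le N.
\end{equation}
Put $\sigma_0:=\sigma$ and
\begin{align*}
\sigma_{j+1}(x,u)&:=\exists y{\le}x{\cdot}x\,\big(y=x{\cdot}x\wedge\exists x{\le}y\,(x=y\wedge\sigma_j(x,u))\big),\\
\varphi_j(x)&:=\exists m{\le}x\,\exists u{\le}m\,\big(x=m{\cdot}m+u\wedge\neg\sigma_j(x,u)\big).
\end{align*}
Then $\sigma_j(x,u)$ is equivalent to $\sigma(x^{2^j},u)$, and $|\varphi_j|=O(j+1)$. Thus $g_j:=g(|\varphi_j|)=2^{o(j)}$. A number has at most one representation $m^2+u$ with $u\le m$.

For a machine $\mathbb B$, let $\mathbb B^\circ$ write the code of $\mathbb B$ on a new tape in $O(|\mathbb B|)$ steps and then run $\mathbb B$ on it. Fix a deterministic machine $\mathbb F$ that works as follows on input $\mathbb B$. It writes $|\mathbb B|$, $u:=\num(\mathbb B^\circ)$ and $h(|\mathbb B^\circ|)$ in unary, counts the number $t$ of steps this takes, and outputs $n:=(2^t)^2+u$ in binary. Then $u\le2^t$, the numbers $|\mathbb B|$ and $h(|\mathbb B^\circ|)$ are $O(\log n)$ and at most $n$, and $\mathbb F$ takes $O(\log n)$ steps.

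Given $j$, choose a machine $\mathbb A$ that accepts $\Tr(\varphi_j)$, with cost $\le n^{g_j+1}$ for all $n\ge n_0$. Let $\mathbb B$ run $\mathbb F$ to get $n$ and then simulate $\mathbb A$ on $1^n$. In the time models it writes out $1^n$, and in the space models it keeps the input position in binary. Pad $\mathbb B$ so that $|\mathbb B|\ge n_0$. Put $\mathbb M:=\mathbb B^\circ$, and let $n$ be the output of $\mathbb F$ on $\mathbb B$.

The machine $\mathbb M$ accepts if and only if $\varphi_j(n)$ is true. In that case it accepts with cost $\le n^{g_j+c}$, where $c$ does not depend on $j$. Choose $j$ with $g_j+c\le2^j$, and let $N:=n^{2^j}\ge h(|\mathbb M|)$. Then
\[
\mathbb M\text{ accepts with cost }\le N\iff\N\models\varphi_j(n)\iff\N\models\neg\sigma(N,\num(\mathbb M)).
\]
This contradicts \eqref{eq:sigma}.
\end{proof}

\section{Succinct Diophantine definitions}\label{sec:succ}

This section develops a calculus for Diophantine definitions with short witnesses. Its goal is closure under summation (Lemma~\ref{lem:sum}).

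\subsection{Relations and functions}
We consider relations $R(\bar n;\bar a)$ with \emph{unary} arguments $\bar n$ in $\N$ and \emph{binary} arguments $\bar a$ in $\Q$. Write $a_i=p_i/q_i$ in lowest terms with $q_i>0$. The \emph{size} of $(\bar n;\bar a)$ is $2+\sum_in_i+\|\bar p\|+\|\bar q\|$. \emph{Short} means of binary length polynomial in this size.

\begin{defn}
$R$ is \emph{succinct} if there is an integer polynomial $P$ such that $P(\bar n,\bar p,\bar q,\bar y)=0$ has a short solution $\bar y$ in $\N$ when $R(\bar n;\bar a)$ holds, and no solution in $\N$ otherwise. A partial function is \emph{succinct} if its values are short and its graph, with the value as a binary argument, is succinct.
\end{defn}

Sums of squares and products give closure under $\wedge$ and $\vee$. An argument may be existentially quantified if, whenever it can be chosen at all, it can be chosen so that the size grows only polynomially. For a rational argument, lowest terms are certified by short B\'ezout coefficients.

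Consequently order, field operations, numerator, denominator, integer part, divisibility and remainder are succinct. Succinct functions are closed under composition and under definition by succinct cases. A unary argument may be replaced by a succinct $\N$-valued function that is polynomially bounded in the unary arguments. We use these rules without comment.

The next lemma adapts \cite[Sections 4 and 5]{oai}. We include a proof because we need the length of the witnesses.

\begin{lem}\label{lem:exp}
The function $(n;a)\mapsto a^n$ is succinct.
\end{lem}

\begin{proof}
It suffices to treat integers $a\ge1$. For integers $b\ge2$ and $x\ge1$, let $G(b,x)$ state that some rational point $(\xi,\eta)=kP_0$ with $\xi\ne0$ satisfies
\[
x\le H(\xi),\qquad H\big((\eta/\xi)^2-\xi\big)\le bH(\xi),\qquad H\big(((\eta+1)/\xi)^2-\xi\big)\le bH(\xi).
\]
By \eqref{eq:height}, the last two conditions force $|k|=O(\log b)$. So the point is short and $G$ is succinct. For large $b$, these two conditions hold for $k=\lfloor\log b/(4\theta)\rfloor$. Hence there are $C,\varepsilon>0$ and $b_0\ge4$ such that for $b\ge b_0$:
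\begin{equation}\label{eq:G}
\log x\le\varepsilon\log^2b\ \Longrightarrow\ G(b,x)\ \Longrightarrow\ \log x\le C\log^2b.
\end{equation}
Enlarge $b_0$ so that $C\log^2b<(b-2)\log(b-1)$ for all $b\ge b_0$.

Let $S(b,x,y)$ state that $x>y\ge0$, $x^2-bxy+y^2=1$ and $y\equiv n\pmod{b-2}$. We claim that $z=a^n$ if and only if there are natural numbers $x',y',b,x,y$ with
\begin{gather*}
S(a+n+3,x',y'),\qquad b\ge b_0+x'+a+n,\qquad S(b,x,y),\qquad G(b,x),\\
z=\big(x-(b-a)y\big)\bmod(ab-a^2-1).
\end{gather*}
Assume these conditions. By Lemma~\ref{lem:pell}, the index of $(x',y')$ is congruent to $n$ modulo $a+n+1$, so it is at least $n$. Thus $a^n\le x'<ab-a^2-1$. The index $k$ of $(x,y)$ satisfies $k\log(b-1)\le C\log^2b$, so $k<b-2$. Since also $n<b-2$ and $k\equiv n\pmod{b-2}$, we get $k=n$. Hence $z=a^n$.

Conversely, choose both indices equal to $n$ and $b:=b_0+x'+a+n+2^{\lceil n/\varepsilon\rceil}$. Then $\log x\le n\log b\le\varepsilon\log^2b$, so $G(b,x)$ holds by \eqref{eq:G}. All these witnesses are short.
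\end{proof}

\subsection{Families of polynomials}
A polynomial over $\Q$ is \emph{$B$-bounded} if its coefficients have a common denominator $\le B$ and their absolute values have sum $\le B$.

\begin{defn}
A family $F=(F_{\bar n})$ of polynomials over $\Q$, in a fixed tuple of variables, is \emph{moderate} if there is a polynomial $s$ such that $F_{\bar n}$ has degree $\le s(\bar n)$ and is $2^{s(\bar n)}$-bounded. It is \emph{succinct} if, in addition, $(\bar n;\bar a)\mapsto F_{\bar n}(\bar a)$ is succinct.
\end{defn}

We often suppress $\bar n$. Fixed polynomials, succinct functions of $\bar n$, and the family $x^n$ are succinct families. Both moderate and succinct families are closed under substitution, and hence under sums, products and $n$-th powers.

Call $G$ \emph{admissible} for the variable $t$ if its leading coefficient in $t$ is always a nonzero rational number. Then $F\dv G$ and $F\bmod G$ denote the quotient and remainder with respect to $t$. They are moderate if $F$ and $G$ are. Indeed, after clearing denominators, long division has at most $\deg F+1$ steps. Each step adds at most $\deg G$ to the degree, and multiplies the sum of the absolute coefficients by at most twice that of $G$.

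If $F(t,\bar x)$ is moderate, then $F(t,\bar a)$ is $B$-bounded for $B=\big(2\prod_i(|p_i|+q_i)\big)^{s(\bar n)}$ with a suitable polynomial $s\ge1$. Such a $B$ is a succinct function of $(\bar n;\bar a)$.

Let $[x]_B$ be the rational number with denominator $\le B$ at distance less than $1/(2B^2)$ from $x$, if there is one. It is unique, and it is a succinct partial function of $x$ and $B$.

\begin{lem}\label{lem:div}\
\begin{enumerate}\itemsep=0pt
\item[(i)] Let $F(t,\bar x)$ be moderate. Assume some succinct function gives $F(T,\bar a)$ for all integers $T\ge T_0(\bar n;\bar a)$, where $T_0$ is succinct and $\N$-valued. Then $F$ is succinct.
\item[(ii)] If $F,G$ are succinct and $G$ is admissible, then $F\dv G$ and $F\bmod G$ are succinct.
\end{enumerate}
\end{lem}

\begin{proof}
First let $F=QG+R$ in $\Q[t]$, where $\deg R<d:=\deg G$ and $Q,G,R$ are $B$-bounded. For integers $T\ge2B^2$ we have
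\begin{equation}\label{eq:lower}
|G(T)|\ge T^d/B-BT^{d-1}\ge T^d/(2B).
\end{equation}
As $|R(T)|\le BT^{d-1}$, we get $|F(T)/G(T)-Q(T)|\le2B^2/T$. The denominator of $Q(T)$ is at most $B$. Therefore
\begin{equation}\label{eq:round}
Q(T)=\big[F(T)/G(T)\big]_B\qquad\text{for all integers }T\ge8B^4.
\end{equation}

For (i), given $a$ and $\bar a$, write $F(t,\bar a)=Q(t)(t-a)+F(a,\bar a)$. The polynomials $Q$, $t-a$ and $F(a,\bar a)$ arise from moderate families by substituting $a,\bar a$. So they are $B$-bounded for a succinct $B$. Take $T:=T_0+8B^4$. Then \eqref{eq:round} gives $Q(T)$, and $F(a,\bar a)=F(T,\bar a)-(T-a)Q(T)$.

For (ii), admissibility ensures that division commutes with substituting $\bar a$ for $\bar x$. So \eqref{eq:round} gives $(F\dv G)(T,\bar a)$ for all $T$ above a succinct threshold, and (i) applies. The remainder is $F-(F\dv G)G$.
\end{proof}

In particular, if $F$ is succinct, then so are
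\begin{itemize}\itemsep=0pt
\item[--] the coefficient $[t^j]F=(F\dv t^j)|_{t=0}$, with $j$ a further unary argument;
\item[--] the truncation $F\bmod t^j$;
\item[--] the derivative $\partial F/\partial t=[s^1]F(t+s,\bar x)$.
\end{itemize}
The geometric sum $\Gamma_n(x,y):=\sum_{m\le n}x^my^{n-m}=(x^{n+1}-y^{n+1})\dv(x-y)$ is succinct as well.

\subsection{The logarithm}
The following lemma is the crucial step. The identities in its proof belong to the classical theory of orthogonal polynomials \cite[Chapter III]{sze}. The point is that one of them determines the numerator of a Pad\'e approximant to the logarithm from two denominators, and the denominators are already succinct.

\begin{lem}\label{lem:log}
The family $\Log_n(w):=\sum_{j=1}^n(-1)^{j-1}w^j/j$ is succinct.
\end{lem}

\begin{proof}
The shifted Legendre polynomials
\[
L_n(t):=[s^n]\big((t+s)^2-(t+s)\big)^n=\frac1{n!}\frac{d^n}{dt^n}(t^2-t)^n
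\]
form a succinct family. They have integer coefficients, degree $n$ and leading coefficient $\binom{2n}n$. Integrating by parts $n$ times shows that $\int_0^1y^jL_n(y)\,dy$ is $0$ for $j<n$ and $n!^2/(2n+1)!$ for $j=n$. Put
\[
W_n(t):=\int_0^1\frac{L_n(t)-L_n(y)}{t-y}\,dy,\qquad
\ell(t):=\int_0^1\frac{dy}{t-y}=\sum_{j\ge1}\frac{t^{-j}}j\quad(t>1).
\]
Then $W_n$ is a polynomial of degree less than $n$, and $n!W_n$ has integer coefficients. The family $W_n$ is moderate. As $t\to\infty$,
\begin{equation}\label{eq:pade}
L_n(t)\ell(t)-W_n(t)=\int_0^1\frac{L_n(y)}{t-y}\,dy=\frac{n!^2}{(2n+1)!}\,t^{-n-1}+O(t^{-n-2}).
\end{equation}
Let $n\ge1$. The polynomial $L_{n-1}W_n-L_nW_{n-1}$ equals $L_n(L_{n-1}\ell-W_{n-1})-L_{n-1}(L_n\ell-W_n)$. By \eqref{eq:pade} it tends to $\binom{2n}n(n-1)!^2/(2n-1)!=2/n$. Hence
\begin{equation}\label{eq:bezout}
L_{n-1}W_n-L_nW_{n-1}=2/n.
\end{equation}
Choose a succinct $B=B(n)$ such that these four polynomials are $B$-bounded.

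\medskip\noindent\textit{Claim.} For an integer $T\ge9B^6$, the value $W_n(T)$ is the only rational $u$ for which there is a rational $v$ such that $u$ and $v$ have denominators $\le B$ and
\[
|u|\le BT^{n-1},\qquad L_{n-1}(T)\,u-L_n(T)\,v=2/n.
\]

\noindent\textit{Proof of the Claim.} By \eqref{eq:bezout}, the pair $(u_0,v_0):=(W_n(T),W_{n-1}(T))$ qualifies. Let $(u,v)$ be another such pair. Eliminating $L_{n-1}(T)$ from the two equations gives
\[
(2/n)(u-u_0)=L_n(T)\,(u_0v-uv_0).
\]
If $u\ne u_0$, then $u_0v-uv_0$ is nonzero with denominator $\le B^4$. By \eqref{eq:lower} we get $|u-u_0|\ge T^n/(4B^5)>2BT^{n-1}$, a contradiction.\hfill$\dashv$

\medskip
The Claim defines $W_n(T)$ succinctly for large $T$, so $W_n$ is succinct by Lemma~\ref{lem:div}\,(i). By \eqref{eq:pade} we have $t^n\ell-t^nW_n/L_n\to0$. Therefore
\[
Q_n(t):=(t^nW_n)\dv L_n=\sum_{j=1}^nt^{n-j}/j,
\]
and this family is succinct. Finally, $\Log_n$ is moderate, $\Log_n(0)=0$, and $\Log_n(w)=-(-w)^nQ_n(-1/w)$ for $w\neq0$.
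\end{proof}

\subsection{Binomials and sums}

\begin{lem}\label{lem:bin}
The families $\Bin_n(w,t):=\sum_{m\le n}\binom tmw^m$ and $\binom tn$ are succinct.
\end{lem}

\begin{proof}
Let $\psi$ be the power series $w/\ln(1+w)$. The polynomial $\mu_n:=1-(\Log_{n+1}\dv w)$ has no constant term. So the succinct family $\psi_n:=\Gamma_n(\mu_n,1)$ agrees with $\psi$ modulo $w^{n+1}$. Substituting $w=e^u-1$ gives
\[
[w^m]\psi^{m+1}=\operatorname*{Res}_{w=0}\frac{dw}{\ln(1+w)^{m+1}}=\operatorname*{Res}_{u=0}\frac{e^u\,du}{u^{m+1}}=\frac1{m!}.
\]
Hence the family
\[
\Exp_n(y):=\sum_{m\le n}\frac{y^m}{m!}=[w^n]\big(\psi_n\cdot\Gamma_n(y\psi_n,w)\big)
\]
is succinct. From $(1+w)^t=e^{t\ln(1+w)}$ we get $\Bin_n(w,t)=\Exp_n(t\,\Log_n(w))\bmod w^{n+1}$. Finally, $\binom tn=[w^n]\Bin_n$.
\end{proof}

\begin{lem}\label{lem:sum}
If $F(t,\bar x)$ is succinct, then so is $\sum_{i<n}F(i,\bar x)$, with $n$ a unary argument.
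\end{lem}

\begin{proof}
The family $\omega(t):=\binom tn$ is succinct and admissible. Its roots $0,\dots,n-1$ are simple. We have
\[
R:=(F\omega')\bmod\omega=\sum_{i<n}F(i,\bar x)\,\frac{\omega(t)}{t-i},
\]
because both sides have degree less than $n$ in $t$ and agree at these roots. Each $t\,\omega(t)/(t-i)$ has the same degree and leading coefficient as $\omega$. So the required sum is $(tR)\dv\omega$.
\end{proof}

\section{$\NP$ is succinctly Diophantine}\label{sec:NP}

In this section we prove Theorem~\ref{thm:DNP}. We first define digit vectors and then use them to check computations.

\subsection{Digit vectors}
For $n,m\ge1$ let
\[
C_{n,m}:=\Big\{\textstyle\sum_{j<n}\epsilon_j2^{mj}\ \Big|\ \epsilon_0,\dots,\epsilon_{n-1}\in\{0,1\}\Big\}.
\]

\begin{lem}\label{lem:digits}
The relation $X\in C_{n,m}$, with $n,m$ unary and $X$ binary, is succinct.
\end{lem}

\begin{proof}
Let $k:=mn$ and let $p_0<p_1<\cdots$ be the odd primes. Put
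\[
\alpha_j:=2^{mj}\Big(\frac{1-p_j^{-2k}}2\Big)^k,\qquad\alpha:=\sum_{j<n}\alpha_j.
\]

\noindent\textit{Claim.} $\alpha$ is a succinct function of the unary arguments $n,m$.

\medskip\noindent\textit{Proof of the Claim.} We arithmetize the definition of $\alpha$, in the manner of \cite{bf}. By Chebyshev's theorem there is a polynomial $N=N(n)\ge n+2$ over $\N$ with $N\ge p_{n-1}$. Let $M:=(N+1)^2$. By Lemmas~\ref{lem:div}, \ref{lem:bin} and~\ref{lem:sum}, the following families are succinct:
\begin{align*}
\delta(t)&:=\tbinom{M+t}M\tbinom{M-t}M,&
\pi(t)&:=\delta\Big(\sum_{a,b<N}\delta\big((a+1)(b+1)-t\big)-2\Big),\\
\rho(t)&:=(1-\delta(t))\dv t,&
r(t)&:=\sum_{a,b\le N}\pi(a)\,\delta(a+b-t).
\end{align*}
We have $\delta(0)=1$, and $\delta(i)=0$ for integers $i$ with $0<|i|\le M$. Let $0\le i\le N$. The inner sum in $\pi(i)$ counts the factorizations of $i$ into two positive integers. So $\pi(i)$ is $1$ if $i$ is prime and $0$ otherwise, and $r(i)$ is the number of primes $\le i$. Moreover, $\rho(i)=1/i$ for $i\ne0$, and $\Bin_n(2^m-1,j)=2^{mj}$ for integers $0\le j<n$. Since $r(p_j)=j+2$, we get
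\[
\alpha=\sum_{j<n}\sum_{i\le N}\pi(i)\,\delta\big(r(i)-j-2\big)\,\Bin_n(2^m-1,j)\,\Big(\frac{1-\rho(i)^{2k}}2\Big)^k.
\]
The summand is a succinct family of polynomials in the variables $i$ and $j$. Apply Lemma~\ref{lem:sum} twice.\hfill$\dashv$

\medskip
As $p_j^{2k}-1$ is even, the reduced denominator of $\alpha_j$ is $q_j:=p_j^{2k^2}$. Hence that of $\alpha$ is $K:=\prod_{j<n}q_j$, and $K$ is succinct too.

Let $X=\sum_j\epsilon_j2^{mj}$ with all $\epsilon_j\in\{0,1\}$. Then $X<2^k$. Since $1-k9^{-k}\le(1-p_j^{-2k})^k\le1$ and $Xk9^{-k}<1$, we have
\begin{equation}\label{eq:approx}
X-1<2^k\sum_j\epsilon_j\alpha_j\le X.
\end{equation}
In particular, $0\le\sum_j\epsilon_j\alpha_j<1$.

Each $q_j$ is a prime power. So $K$ divides $z^2-z$ if and only if for every $j$ there is $\epsilon_j\in\{0,1\}$ with $z\equiv\epsilon_j\pmod{q_j}$. By the Chinese remainder theorem, every pattern $\bar\epsilon$ occurs for some $z$ with $0\le z<K$. For this $z$, the number $z\alpha-\sum_j\epsilon_j\alpha_j=\sum_j(z-\epsilon_j)\alpha_j$ is an integer. Thus $\sum_j\epsilon_j\alpha_j$ is the fractional part of $z\alpha$. By \eqref{eq:approx},
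\[
X\in C_{n,m}\iff\exists z\in\N\ \Big(z<K\ \wedge\ K\mid z^2-z\ \wedge\ X=\big\lceil2^k(z\alpha-\lfloor z\alpha\rfloor)\big\rceil\Big).
\]
The right-hand side is succinct.
\end{proof}

\subsection{Computations}

\begin{proof}[Proof of Theorem~\ref{thm:DNP}]
We must show that $R$ is succinct with binary arguments. Using the pairing $(a+b)^2+a$, we may assume $R\subseteq\N$.

Take a deterministic one-tape verifier for $R$ that runs in polynomial time, tolerates leading zeros in its input and ignores surplus certificate bits. Write the rows of its computation table one after the other, separated by $\#$. As usual, this gives a finite alphabet $\Sigma\supseteq\{0,1,\#,\triangleright,\$,\top\}$, a function $f:\Sigma^3\to\Sigma$ and a polynomial $w=w(n)\ge n+3$ with the following property. For $n\ge1$, a number $a=\sum_{j<n}a_j2^j$ with bits $a_j$ is in $R$ if and only if some word $\sigma_0\cdots\sigma_{w^2-1}$ over $\Sigma$ satisfies:
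\begin{enumerate}\itemsep=0pt
\item[(a)] $\sigma_0\cdots\sigma_w\in\#\,\triangleright\,a_0\cdots a_{n-1}\,\$\,\{0,1\}^{w-n-3}\,\#$;
\item[(b)] $\sigma_{i+w+1}=f(\sigma_i,\sigma_{i+1},\sigma_{i+2})$ for all $i<L:=w^2-w-1$;
\item[(c)] the accepting symbol $\top$ occurs.
\end{enumerate}
Here $\triangleright$ stands for the head in its initial state.

Let $m:=n+|\Sigma|+3$ and $\beta:=2^m$. The functions $U_l:=(\beta^l-1)/(\beta-1)$ and $X[i,l]:=\lfloor X/\beta^i\rfloor\bmod\beta^l$ are succinct, with $n,i,l$ unary. Represent a word by the numbers $X_\sigma:=\sum_{i:\sigma_i=\sigma}\beta^i$ for $\sigma\in\Sigma$. Since $|\Sigma|<\beta$, the tuples that represent words are exactly those in $C_{w^2,m}$ with sum $U_{w^2}$.

The $l$ letters starting at position $i$ lie in $S\subseteq\Sigma$ if and only if $\sum_{\sigma\in S}X_\sigma[i,l]=U_l$. A fixed number of such equations expresses the format in (a). Since $\beta\equiv2\pmod{\beta-2}$ and $2^n\le\beta-2$, the input bits are those of $a$ if and only if
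\[
a=X_1[2,n]\bmod(\beta-2).
\]
Condition (b) holds if and only if for every $(\sigma,\tau,\upsilon)\in\Sigma^3$ there are $Y_1,Y_2,Y_3\in C_{L,m}$ with
\[
X_\sigma[0,L]+X_\tau[1,L]+X_\upsilon[2,L]+Y_1+Y_2+Y_3=2U_L+X_{f(\sigma,\tau,\upsilon)}[w+1,L].
\]
Indeed, there are no carries in base $\beta\ge8$. So the equation says that at each position the first three digits have sum at most $2$, unless the last number has digit $1$ there. Condition (c) is $X_\top>0$.

By Lemma~\ref{lem:digits}, the relation ``$a<2^n$ and $a\in R$'' is succinct with $n\ge1$ unary. Now quantify $n$ existentially. This is allowed because $n=\|a\|+1$ is a possible choice.
\end{proof}

\begin{cor}\label{cor:uniform}
There is an integer $c\ge1$ with the following property. From $r$ and a nondeterministic machine $\mathbb A$ with $r$ binary inputs, one can compute terms $p,q$ and a number $d$ such that $p(\bar a,\bar y)=q(\bar a,\bar y)$ is solvable in $\N$ if and only if $\mathbb A$ accepts $\bar a$. If $\mathbb A$ accepts in $t$ steps, there is a solution of length at most $d\,(t+\|\bar a\|+1)^c$.
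\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:DNP} once, to the relation ``the machine numbered $u$ accepts $x$ in at most $\|z\|$ steps''. For $x$ substitute an iterated pairing of $\bar a$. For $u$ substitute the number of a machine that decodes $x$ and runs $\mathbb A$. Count $z$ among the unknowns, and move negative terms to the other side of the equation.
\end{proof}

\section{Provability of weak forms of MRDP}\label{sec:prov}

We now translate between running times and levels. In this section $\varphi(\bar x)$ is a $\Delta_0$-formula with $\bar x$ nonempty, machines receive $\bar x$ in binary, and $n:=\max\{\bar x,2\}$. The constant $c$ is the one from Corollary~\ref{cor:uniform}.

\begin{lem}\label{lem:translate}\
\begin{enumerate}\itemsep=0pt
\item[(i)] If a true $\Pi_1$-theory $T$ proves MRDP for $\varphi$ at level $e$, then $\varphi$ is accepted in nondeterministic time $O(n^{2e})$. For fixed $e$ and c.e.\ $T$, the machine and the implied constant are computable from $\varphi$.
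\item[(ii)] Let $\mathbb A$ accept $\varphi$ in nondeterministic time $d\,n^\gamma$, where $\gamma>0$ is rational, and let $e\ge c\gamma$ be an integer. Then two true $\Pi_1$-sentences prove MRDP for $\varphi$ at level $e$. They are computable from $\varphi,\mathbb A,d,\gamma,e$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) we argue as in \cite[Theorem 5.4]{cmy}. Add $I\Delta_0$ to $T$. By Theorem~\ref{thm:parikh}, $T$ proves \eqref{eq:level} with $\bar y$ bounded by a term $s(\bar x,z)$. Put $z:=2^{n^e}$, guess $\bar y<s(\bar x,z)$ and check $p=q$. The guess has length $O(n^e)$, and the check takes time $O(n^{2e})$. This is correct because $T$ is true. If $T$ is c.e., then $p,q,s$ are found by proof search.

For (ii), take $p,q$ from Corollary~\ref{cor:uniform}. When $\varphi(\bar x)$ holds, there is a solution of length $O(n^{c\gamma})\le O(n^e)$, with a computable constant. So one can compute $D\in\N$ such that the following are true:
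\begin{gather*}
\forall\bar x\,\bar y\ \big(p=q\to\varphi(\bar x)\big),\\
\forall\bar x\,z\ \Big(\textstyle\bigwedge_i2^{x_i^e}\le z\wedge\varphi(\bar x)\to\exists\bar y{<}(z+2)^D\ p=q\Big).
\end{gather*}
Both sentences are $\Pi_1$, and together they imply \eqref{eq:level}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $g$ has positive integer values. Conversion between unary and binary takes time $O(n)$. So Lemma~\ref{lem:translate} turns level $g$ into exponent $2g$, and exponent $g$ into level $cg$; for the theory, collect the two sentences of each $\varphi$. This proves the equivalence, both for $2^{o(k)}$ and for $2^{O(k)}$. With $2^{O(k)}$, statement (i) holds by exhaustive search. With $2^{o(k)}$, it implies $\phalt\notin\paraAC$ by Theorem~\ref{thm:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
In (i) and (ii), the directions from right to left follow from Lemma~\ref{lem:translate}\,(i).

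Assume $\ptruth\in\para\NP$. Then there is an integer $c'\ge1$ such that from $\varphi(x)$ we can compute $d$ and a machine that accepts $\varphi$ in time $d\,n^{c'}$. The sentences from Lemma~\ref{lem:translate}\,(ii) form a true c.e.\ $\Pi_1$-theory, which proves MRDP for all $\varphi(x)$ at level $cc'$. This gives (i).

Assume $\ptruth^*\in\para\NP$, with running time $f(k)\,n^{c'}$ for parameter $k$, a computable $f$ and an integer $c'\ge1$. Put $l:=cc'$. Given $\varphi(x_1,\dots,x_r)$, obtain a $\Delta_0$-formula $\varphi'$ by substituting $\sum_{j<l}x_{ij}b^j$ for each $x_i$, where $b$ and the $x_{ij}$ are new variables. To accept $\varphi$, compute $b:=\lfloor n^{1/l}\rfloor+1$ and the digits $x_{ij}$ of the $x_i$ in base $b$. Then run the assumed algorithm on $\varphi'$ and these numbers, which are all at most $2n^{1/l}$. This takes time $d\,n^{1/c}$, with $d$ computable from $\varphi$. Lemma~\ref{lem:translate}\,(ii) applies with $e=1$, and (ii) follows as before.

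For (iii), let $T$ be the set of true $\Pi_1$-sentences. If $T+\Omega_1$ proves MRDP, then Theorem~\ref{thm:parikh} puts every $\Delta_0$-relation in $\NP$. By padding, $\LINH$ contains a $\coNP$-complete problem, so $\NP=\coNP$.

Conversely, assume $\NP=\coNP$. Then every $\Delta_0$-formula $\varphi(\bar x)$ defines a relation in $\NP$. By Theorem~\ref{thm:DNP} there are $p,q,d$ such that $T$ contains the universal closures of $p=q\to\varphi(\bar x)$ and of
\[
2^{(\|\bar x\|+2)^d}\le z\wedge\varphi(\bar x)\to\exists\bar y{\le}z\ p=q.
\]
Since $I\Delta_0+\Omega_1$ proves that such a $z$ exists, $T+\Omega_1$ proves $\varphi(\bar x)\leftrightarrow\exists\bar y\ p=q$.
\end{proof}

\section{Comparison of the hypotheses}\label{sec:comp}

The results fit together as follows. The left column refers to provability of MRDP in some true $\Pi_1$-theory, which is c.e.\ in the first two rows.
\[
\begin{array}{ccc}
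\text{for small numbers}&\Longleftrightarrow&\ptruth^*\in\para\NP\\
\Downarrow&&\Downarrow\\
\text{for all $\varphi(x)$ at a fixed level}&\Longleftrightarrow&\ptruth\in\para\NP\\
\Downarrow&&\Downarrow\\
\text{for all $\varphi(x)$ at level }2^{o(k)}&\Longleftrightarrow&\text{nondeterministic time }n^{2^{o(k)}}\\
&&\Downarrow\\
&&\phalt\notin\paraAC\\
&&\Downarrow\\
&&\NE\not\subseteq\LINH
\end{array}
\]
In particular, \cite[Theorem 1.3]{cmy} holds with a stronger conclusion:

\begin{cor}
If $I\Delta_0$ proves MRDP for small numbers, then $\phalt\notin\paraAC$.
\end{cor}

The conjecture $\phalt\notin\paraAC$ itself remains open. So does the provability of MRDP in $I\Delta_0$ or $I\Delta_0+\Omega_1$, since our theories take the correctness of the Diophantine definitions as axioms. It is natural to ask whether $I\Delta_0+\Omega_1$ proves some version of Theorem~\ref{thm:DNP}.

\begin{thebibliography}{99}\itemsep=0pt
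\bibitem{am} L. Adleman and K. Manders. Diophantine complexity. In \emph{17th FOCS}, 81--88, 1976.
\bibitem{bf} L. Babai and L. Fortnow. Arithmetization: a new method in structural complexity theory. \emph{Computational Complexity} 1:41--66, 1991.
\bibitem{co} D. Cantone and E. G. Omodeo. On the proof of the Diophantine singlefold-ness conjecture: canonical height quotients and exact witness transfer. arXiv:2611.38234, 2026.
\bibitem{cmy} Y. Chen, M. M\"uller and K. Yokoyama. A parameterized halting problem, $\Delta_0$ truth and the MRDP theorem. arXiv:2211.06121, 2022. Statement numbers refer to this version.
\bibitem{cre} J. E. Cremona. \emph{Algorithms for Modular Elliptic Curves}. 2nd edition, Cambridge University Press, 1997.
\bibitem{hp} P. H\'ajek and P. Pudl\'ak. \emph{Metamathematics of First-Order Arithmetic}. Springer, 1993.
\bibitem{jm} J. P. Jones and Y. V. Matijasevi\v c. Register machine proof of the theorem on exponential Diophantine representation of enumerable sets. \emph{Journal of Symbolic Logic} 49:818--829, 1984.
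\bibitem{lag} J. C. Lagarias. Succinct certificates for solutions to binary quadratic Diophantine equations. arXiv:math/0611209, 2006.
\bibitem{ma} K. Manders and L. Adleman. NP-complete decision problems for binary quadratics. \emph{Journal of Computer and System Sciences} 16:168--184, 1978.
\bibitem{mat} Y. V. Matiyasevich. \emph{Hilbert's Tenth Problem}. MIT Press, 1993.
\bibitem{oai} OpenAI. Single-fold Diophantine representations. Preprint, \texttt{github.com/openai/math}, September 2026.
\bibitem{par} R. Parikh. Existence and feasibility in arithmetic. \emph{Journal of Symbolic Logic} 36:494--508, 1971.
\bibitem{sil} J. H. Silverman. \emph{The Arithmetic of Elliptic Curves}. 2nd edition, Springer, 2009.
\bibitem{sze} G. Szeg\H o. \emph{Orthogonal Polynomials}. 4th edition, American Mathematical Society, 1975.
\bibitem{wil} A. J. Wilkie. Applications of complexity theory to $\Sigma_0$-definability problems in arithmetic. In \emph{Model Theory of Algebra and Arithmetic}, Lecture Notes in Mathematics 834, 363--369, Springer, 1980.
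\end{thebibliography}

\end{document}
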